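\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[utf8]{inputenc}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\sV}{\mathscr V}
\newcommand{\sU}{\mathscr U}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sB}{\mathscr B}
\newcommand{\sA}{\mathscr A}
\newcommand{\sF}{\mathscr F}
\newcommand{\MM}{\mathsf M}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bk}{\mathbf k}
\newcommand{\ba}{\mathbf a}
\newcommand{\bq}{\mathbf q}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\den}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Rational points and torus actions of complexity one]{Rational points on varieties with\\ a torus action of complexity one}
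\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manin's conjecture, with Peyre's constant, is proved for all split smooth projective rational varieties over $\QQ$ on which a torus acts with general orbits of codimension one, provided that at most one member of the pencil of orbit closures is non-reduced. The dimension, the Picard rank and the number of torsor equations are arbitrary. A family of cubic surfaces with moduli is a special case.
\end{abstract}

\maketitle

\section{Introduction.}

Fix $r\ge2$, distinct integers $c_1,\dots,c_r$, and monomials
$$
M_0=x_{01}^{l_1}\cdots x_{0n_0}^{l_{n_0}},\qquad M_i=x_{i1}\cdots x_{in_i}\quad(1\le i\le r)
$$
in disjoint non-empty sets of variables, with arbitrary positive exponents $l_j$. The equations
\begin{equation}\label{eq}
M_1-c_1M_0=M_2-c_2M_0=\dots=M_r-c_rM_0
\end{equation}
define an affine variety $\sY$. We allow finitely many further coordinates that do not occur in \eqref{eq}, and write $\bx=(x_\nu)$ for the vector of all coordinates. A simple instance is the cone $x_0y_0+x_1y_1+x_2y_2=0$. Blomer and Br\"udern \cite{BB} counted its integer points in boxes by the circle method, and deduced a strong form of Manin's conjecture for the associated threefold. We take up both problems for the general system \eqref{eq}.

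A \emph{box} $\sB$ is a product of intervals $I_\nu$, each contained in $[X_\nu,2X_\nu]$ or in $[-2X_\nu,-X_\nu]$, where $X_\nu\ge1$. Put
$$
P_i=M_i(\mathbf X),\quad P=\max_{0\le i\le r}P_i,\quad \Lambda=P/\min_{0\le i\le r}P_i,\quad L=\log 3P,\quad V=P^{1-r}\prod_\nu X_\nu .
$$
Let $R(\sB)$ be the number of integer solutions of \eqref{eq} in $\sB$, and let $R(\sB;\bq,\ba)$ count those with $x_\nu\equiv a_\nu\bmod q_\nu$ for all $\nu$. Let $\omega$ be the Gelfand--Leray form of the $r-1$ equations \eqref{eq}, and let $\vol(\sB)$ be the $|\omega|$-measure of $\sB\cap\sY(\RR)$. The local densities are
$$
\sigma_p=\lim_{k\to\infty}p^{k(r-1)}\operatorname{meas}\Big\{\bx\in\prod_\nu(a_\nu+q_\nu\ZZ_p):\ \eqref{eq}\text{ holds modulo }p^k\Big\}.
$$

\begin{thm}\label{thm1}
Let $A\ge1$ and $\varepsilon>0$. Every box satisfies $R(\sB)\ll V\Lambda^\varepsilon$. If $\Lambda\le L^A$, and if $q_\nu\le L^A$ and $X_\nu\ge\exp(\sqrt{\log P})$ for all $\nu$, then
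$$
R(\sB;\bq,\ba)=\vol(\sB)\prod_p\sigma_p+O(VL^{-A}).
$$
With $\kappa=1/(4\deg M_0)$, one has $\sigma_p=\prod_\nu|q_\nu|_p+O(p^{-1-\kappa})$, uniformly in $\bq$ and $\ba$.
\end{thm}

The equations \eqref{eq} describe the universal torsors of a large class of varieties. Let $\sV$ be a smooth projective geometrically integral variety over $\QQ$ of dimension $n\ge2$, with a faithful action of $\mathbb G_m^{n-1}$. Such an action is said to have \emph{complexity one}; complexity zero is the toric case. Suppose that the field of invariant rational functions is $\QQ(t)$. Then $t$ defines a pencil without fixed components whose general member is the closure of an orbit. Over $\overline\QQ$, finitely many members are reducible or non-reduced, and we call these \emph{special}. There are also finitely many invariant prime divisors that lie in no member, and we call these \emph{horizontal}. We say that $\sV$ is \emph{split} if the horizontal divisors and the components of the special members are defined over $\QQ$. In that case, choose at least three members defined over $\QQ$, including all special ones. Let $\sU$ be the complement of these members and of the horizontal divisors.

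Fix an adelic metric on the anticanonical bundle. By this we mean a continuous metric at the real place and a locally constant metric at each prime, all but finitely many of which come from one integral model. It defines a height and local Tamagawa measures $m_v$ on $\sV(\QQ_v)$; see \cite{Pe}. Let $N(B)$ be the number of points in $\sU(\QQ)$ of height at most $B$. Write $\rho$ for the rank of $\Pic\sV$, $K$ for the canonical class and $\mathscr C$ for the dual of the effective cone, and put
$$
\alpha=\frac1{(\rho-1)!}\int_{\mathscr C}e^{K\cdot y}\dd y,
$$
where the lattice dual to $\Pic\sV$ has covolume one.

\begin{thm}\label{thm2}
Suppose that $\sV$ is split and that at most one member of the pencil is non-reduced. Then
$$
N(B)\sim\alpha\, m_\infty(\sV(\RR))\prod_p\Big(1-\frac1p\Big)^{\rho}m_p(\sV(\QQ_p))\cdot B(\log B)^{\rho-1}.
$$
\end{thm}

This is the formula predicted by Manin \cite{FMT} and Peyre \cite{Pe}. No positivity of $-K$ is assumed; it turns out that $-K$ is always big. The number of special members is arbitrary, and so is the number of their components. The theorem applies, for example, to the threefold in \cite{BB}, and to the smooth Fano fourfolds
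$$
\sum_{i=0}^3x_iy_i=\sum_{i=0}^3a_ix_iy_i=0
$$
in $\mathbb P^3\times\mathbb P^3$, with distinct rational $a_i$. The latter have a modulus, the cross ratio of the $a_i$, and no dense orbit under their automorphism group. The same is true of the following surfaces, of singularity type $2\mathbf A_2$.

\begin{thm}\label{thm3}
Let $a_1,a_2,a_3\in\QQ$ be distinct. The number of rational points of height at most $B$ on the cubic surface
$$
x_0x_1x_3=(x_2-a_1x_3)(x_2-a_2x_3)(x_2-a_3x_3),
$$
outside its seven lines, is asymptotic to $cB(\log B)^6$, where $c>0$ is Peyre's constant.
\end{thm}

For toric varieties the conjecture was proved by Batyrev and Tschinkel \cite{BT}, and Salberger \cite{Sa} approached it through universal torsors. Other varieties with a dense orbit have been studied extensively; see \cite{FMT} and the recent preprint \cite{Eq}. In complexity one, the most general earlier work known to us is that of Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG}, which builds on \cite{BB2}. It concerns torsors given by a single equation, under several auxiliary hypotheses. The spherical varieties treated there lead to the case $r=2$, $n_1=n_2=2$ of \eqref{eq}. Among surfaces, Le Boudec \cite{LB} settled the degeneration of Theorem \ref{thm3} in which two of the $a_i$ coincide, and Loughran \cite{Lo} treated a singular quartic del Pezzo surface through a divisor problem for four linear forms. We know of no earlier case of the conjecture in complexity one that allows arbitrarily many special members.

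When $r$ is large, the solutions of \eqref{eq} are no longer governed by ordinary Fourier analysis. Matthiesen \cite{Ma} evaluated linear correlations of the divisor function by the methods of Green and Tao, and Browning, Matthiesen and Skorobogatov \cite{BMS} applied such ideas to rational points. These qualitative results do not suffice here. The height confines each divisor to a dyadic interval, which reduces the main term by a power of $\log P$. Moreover, the values of $M_0$ may be as sparse as the $l$-th powers.

We rely instead on three quantitative theorems: the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, the equidistribution theorem of Leng \cite{Le}, and a polynomial von Neumann theorem of Kravitz, Kuca and Leng \cite{KKL}. The representation function of $M_i$ is a sum of arithmetic progressions. In Section 2 we show that such a sum is Gowers uniform as soon as it is equidistributed to small moduli. This adapts the type I arguments of \cite{GT2} and \cite{Le} (compare \cite{TW}) to arbitrary residue classes. To deal with $M_0$, we cover its variables by polynomial curves along which $M_0$ has leading coefficient at most a small power of $P$. Uniformity is then needed only in the residue classes modulo that coefficient, and there Section 2 still applies. Theorem \ref{thm2} follows from Theorem \ref{thm1} by summation over boxes.

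We obtain only the leading term in Theorem \ref{thm2}. Also, the method does not allow a second non-reduced member. The corresponding form of Theorem \ref{thm1} would count the solutions of $x_1x_2=y^l+z^l$, a divisor problem that is unsolved for large $l$.

Throughout, $e(x)=e^{2\pi ix}$ and $[H]=\{1,\dots,H\}$. We write $\tau(n)$ for the number of divisors of $|n|$, and $\Omega(n)$ for the number of its prime factors with multiplicity. A \emph{progression of modulus $d$} is the intersection of an interval with a residue class modulo $d$. Implicit constants may depend on \eqref{eq}, $A$ and $\varepsilon$, and later on $\sV$ and the metric.

\section{Sums of progressions}

Put $\Delta_kf(n)=f(n)\overline{f(n+k)}$ and $\Delta_{\bk}=\Delta_{k_1}\cdots\Delta_{k_s}$. For $f$ supported on $[H]$, the Gowers norm $\|f\|_{U^s[H]}$ is the $2^s$-th root of the quotient of $\sum_{n,\bk}\Delta_\bk f(n)$ by the same sum for $1_{[H]}$.

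\begin{lem}\label{typeI}
For each $s\ge1$ there is a number $C$ with the following property. Let $0<\delta<1/10$, $K_0=\exp((\log1/\delta)^C)$ and $K_0\le H\le e^{1/\delta}$. Let $f=\sum\gamma_\sA1_\sA$ be a linear combination of progressions $\sA\subset[H]$ with moduli at most $H/K_0$. Suppose that $|f|\le1$, and that for each $d$ the sum of $|\gamma_\sA|$ over the $\sA$ of modulus $d$ is at most $1$. If $\|f\|_{U^{s+1}[H]}\ge\delta$, then there is a progression $\sA_0$ with
$$
\Big|\sum_{n\in\sA_0}f(n)\Big|\ge H/K_0.
$$
\end{lem}

We first state the results that enter the proof, in the terminology of \cite[\S2]{Le}. In this section $\MM$ denotes a number not exceeding $\exp((\log1/\delta)^{O_s(1)})$. It may change at each occurrence, but never depends on $C$. Call a nilsequence $F(g(n)\Gamma)$ \emph{admissible} if $G/\Gamma$ has degree at most $s$, dimension at most $(\log1/\delta)^{O_s(1)}$ and complexity at most $\MM$, and $F$ has Lipschitz norm at most $\MM$. Its \emph{step} $j$ is that of $G$, and $G_{(j)}$ is the $j$-th term of the lower central series.

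\smallskip
(a) If $|f|\le1$ and $\|f\|_{U^{s+1}[H]}\ge\delta$, then $|\sum_n f(n)\phi(n)|\ge H/\MM$ for some admissible nilsequence $\phi$ \cite[Theorem 1.2]{LSS}.

(b) Up to a prescribed uniform error $1/\MM$, the function $F$ is a sum of at most $\MM$ functions of Lipschitz norm at most $\MM$, each of which has a vertical frequency $\xi$ of size at most $\MM$. This means that $F(hx)=e(\xi(h))F(x)$ for $h\in G_{(j)}$ \cite[Lemma A.6]{Le}.

(c) Let $F$ have such a frequency $\xi\ne0$, and let $|\sum_{n\le H'}F(g(n)\Gamma)|\ge H'/\MM$. Then either $H'\le\MM$, or there are at most $\dim G$ horizontal characters $\eta_i$ of size at most $\MM$ such that $\|\eta_i\circ g\|_{C^\infty[H']}\le\MM$ and $\xi$ vanishes on $G'_{(j)}$, where $G'=\bigcap\ker\eta_i$. This is the main theorem of \cite{Le}.

(d) Let $g(0)=1$, and let $\eta_i$ be horizontal characters of size at most $\MM$ with $\|\eta_i\circ g\|_{C^\infty[H]}\le\MM$. Then $g=g_1g'g_2$ with polynomial sequences such that $g_1$ is $(\MM,H)$-smooth, $g'$ takes values in $G'=\bigcap\ker\eta_i$, and $g_2$ is $\MM$-rational, with $g_2(n)\Gamma$ of period at most $\MM$. Admissibility is preserved on translating $F$ by an element with coordinates at most $\MM$, on restricting to $G'$, and on passing to the quotient by $G'_{(j)}$ when $F$ is invariant under that group \cite[Lemma A.1 and Appendix B]{Le}.

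(e) Let $0<\sigma<1/2$ and $0<\lambda\le\sigma/4$. If $\|\beta d^k\|\le\lambda$ for at least $\sigma D$ integers $d\in[D]$, then $\|q\beta\|\le\lambda\sigma^{-O_k(1)}D^{-k}$ for some $1\le q\le\sigma^{-O_k(1)}$. For $D\le\sigma^{-O_k(1)}$ one takes $q=d^k$. Otherwise see \cite[Lemma 4.5]{GT1}.

\medskip
{\it Proof of Lemma \ref{typeI}.} We show, for $j=s,s-1,\dots,0$, that there are a progression $\sA_0\subset[H]$ and an admissible nilsequence $\phi(n)=F(g(n)\Gamma)$ of step at most $j$ with
\begin{equation}\label{corr}
\Big|\sum_{n\in\sA_0}f(n)\phi(n)\Big|\ge H/\MM.
\end{equation}
The case $j=s$ is (a). When $j=0$ the sequence $\phi$ is constant, and the lemma follows.

Suppose that \eqref{corr} holds with step $j\ge1$. After translating $F$ we may assume that $g(0)=1$, and by (b) that $F$ has a vertical frequency $\xi$. The modulus $d_0$ of $\sA_0$ is at most $\MM$. We claim that there are horizontal characters $\eta_i$ as in (d) for which $\xi$ vanishes on $G'_{(j)}$. If $\xi=0$, the empty family will do.

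Let $\xi\ne0$. Insert the expansion of $f$ into \eqref{corr} and divide the moduli into $O(1/\delta)$ dyadic ranges. The progressions of modulus $d$ contribute at most $\MM H/d$. Hence there are $D\le H/K_0$ and at least $D/\MM$ integers $d\in[D,2D]$ for which some $\sA$ of modulus $d$ satisfies $|\sum_{\sA\cap\sA_0}\phi|\ge H/(D\MM)$. On splitting $\sA\cap\sA_0$ into classes modulo $dd_0$, we find integers $b_d\ll H$ and $H_d\ll H/D$ with
$$
\Big|\sum_{m\le H_d}\phi(b_d+dd_0m)\Big|\ge\frac H{D\MM}.
$$
In particular $H_d\ge H/(D\MM)\ge K_0/\MM$. If $C$ is large, the second alternative in (c) therefore holds for the sequence $g(b_d+dd_0m)$. There are at most $\MM$ possible families $(\eta_i)$, so one family serves for at least $D/\MM$ values of $d$.

Let $\eta$ belong to this family, and write $\eta(g(n))=\sum_{k\le s}\beta_kn^k$. The smoothness bound in (c) gives
$$
\Big\|s!\,(dd_0)^k\sum_{i\ge k}\binom ik\beta_ib_d^{i-k}\Big\|\le\MM(D/H)^k\qquad(1\le k\le s).
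$$
Suppose that some $q\le\MM$ satisfies $\|q\beta_i\|\le\MM H^{-i}$ for all $i>k$. Then
$$
\|s!\,qd_0^k\beta_kd^k\|\le\MM(D/H)^k
$$
for all our $d$. The right hand side is at most $\MM/K_0$, so (e) yields $q'\le\MM$ with $\|q'\beta_k\|\le\MM H^{-k}$. By descending induction on $k$ we obtain $q\le\MM$ with $\|q\eta\circ g\|_{C^\infty[H]}\le\MM$. Replacing each $\eta$ by such a multiple does not change $G'$. This proves the claim.

Now factor $g$ by (d). Divide $\sA_0$ into at most $\MM$ progressions on each of which $g_2(n)\Gamma=h_2\Gamma$ is constant and $g_1(n)$ is close to a constant $h_1$. Here $h_1$ and $h_2$ have coordinates at most $\MM$. We can arrange that on each piece $\phi(n)$ differs from
$$
F\big(h_1h_2\cdot h_2^{-1}g'(n)h_2\,\Gamma\big)
$$
by at most half the factor $1/\MM$ in \eqref{corr}. The group $G'$ contains $[G,G]$, so $h_2^{-1}g'(n)h_2$ is a polynomial sequence in $G'$. The group $G'_{(j)}$ is central in $G$ and is annihilated by $\xi$, so $x\mapsto F(h_1h_2x\Gamma)$ is invariant under it. The displayed sequence is therefore admissible of step at most $j-1$. On one of the pieces it satisfies \eqref{corr}, and the induction is complete.

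\section{Polynomial shifts}

The next lemma is a variant of a theorem in \cite{KKL}. We need uniformity in the lower order coefficients of the polynomial, which may be very large.

\begin{lem}\label{vN}
For each $E\ge1$ there are $s$ and $C$, depending only on $E$ and $c_1,\dots,c_r$, with the following property. Let $0<\delta<1/2$, and let $Z\ge\delta^{-C}$ be an integer. Let $h\in\ZZ[z]$ have degree $E$ and leading coefficient $\pm\beta$, where $\delta P\le\beta Z^E\le P$, and suppose that $|h(z)|\le P$ on $[Z]$. Let $g_1,\dots,g_r:\ZZ\to\CC$ be bounded by $1$ and supported on $[-P,P]$, with
$$
\Big|\frac1Z\sum_{z\le Z}\sum_{v\in\ZZ}\prod_{i=1}^rg_i(v+c_ih(z))\Big|\ge\delta P.
$$
Put $H=\lfloor3P/\beta\rfloor$. Then for each $i$ there is an integer $a$ such that $m\mapsto g_i(a+\beta m)$ is supported on $[H]$ and has $U^{s+1}[H]$-norm at least $\delta^C$.
\end{lem}

{\it Proof.} Put $W=Z^E$ and $\gamma(z)=(z,z^2,\dots,z^E)$, and let $\mathbf e$ be the last unit vector in $\ZZ^E$. We use the following case of \cite[Theorem 1.6]{KKL}. Let $G_1,\dots,G_r:\ZZ^E\to\CC$ be bounded by $1$ and supported in a cube of side $O(W)$, and let $Z\ge\delta^{-C}$. If
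\begin{equation}\label{kkl1}
\Big|\frac1Z\sum_{z\le Z}\sum_{\bx\in\ZZ^E}\prod_{i=1}^rG_i\big(\bx+(c_i-c_1)\gamma(z)\big)\Big|\gg\delta W^E,
\end{equation}
then for each $i$ one has
\begin{equation}\label{kkl2}
\sum_{\bk\in\ZZ^s}\varpi_i(\bk)\sum_{\bx\in\ZZ^E}\Delta_{k_1\mathbf e}\cdots\Delta_{k_s\mathbf e}G_i(\bx)\gg\delta^{O(1)}W^E.
\end{equation}
Here $s=O(1)$, and $\varpi_i$ is a probability measure, independent of the functions, that is supported on $|\bk|\ll W$ and is $O(W^{-s})$ pointwise. The left hand side of \eqref{kkl2} is a power of a box norm, and so is non-negative for every $G_i$.

Let $P_1$ be an integer of size $C_1P$, with $C_1$ a large constant, and let $\tilde g_i$ be the extension of $g_i$ with period $P_1$. Write $h(z)=h(0)+\pi(\gamma(z))$ with an integral linear form $\pi$. For $v\bmod P_1$, define
$$
G_{i,v}(\bx)=\tilde g_i\big(v+c_ih(0)+\pi(\bx)\big)
$$
on a cube, and let $G_{i,v}$ vanish elsewhere. For $i=1$ the cube is $[W]^E$. For $i>1$ it has side $O(W)$ and contains all translates of $[W]^E$ by $(c_i-c_1)\gamma(z)$. By translation in $v$, the mean over $v\bmod P_1$ of the sum in \eqref{kkl1} equals $W^E/P_1$ times the sum in the hypothesis. Thus \eqref{kkl1}, and hence \eqref{kkl2}, holds for a proportion $\gg\delta$ of all $v$.

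Now average \eqref{kkl2} over all $v$. We have $\pi(\mathbf e)=\pm\beta$ and $\beta|\bk|\ll P$, so for large $C_1$ the periodic extension creates no new terms. Hence each $\bx$ contributes either $0$ or $P_1^{-1}\sum_{v\in\ZZ}\Delta_{\pm\beta\bk}g_i(v)$. Cauchy's inequality now gives
$$
\sum_{\bk\in\ZZ^s}\Big|\sum_{v\in\ZZ}\Delta_{\beta\bk}g_i(v)\Big|^2\gg\delta^{O(1)}P^2W^s.
$$
Split $v$ into classes modulo $\beta$, with representatives $-P-\beta\le a<-P$, and apply Cauchy's inequality again. For some $a$, the function $g(m)=g_i(a+\beta m)$ satisfies
$$
\sum_{\bk\in\ZZ^s}\Big|\sum_m\Delta_\bk g(m)\Big|^2\gg\delta^{O(1)}(P/\beta)^2W^s\gg\delta^{O(1)}H^{s+2}.
$$
The left hand side is the sum that defines $\|g\|_{U^{s+1}[H]}$, and the lemma follows.

\section{The circle method}

We begin the proof of Theorem \ref{thm1}. A coordinate that does not occur in \eqref{eq} contributes an independent factor $|I_\nu|/q_\nu+O(1)$, so we may suppose that there is none. We may also suppose that $\sB$ meets $\sY(\RR)$. On $\sY$, any two of the $M_i$ determine the others linearly. Hence all $P_i$, with at most one exception, are $\gg P$. With $X_0=\prod_jX_{0j}$ and $P'=\min_{i\ge1}P_i$, this shows that $V\asymp X_0P'$.

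From now on every variable $x_\nu$ runs over the integers in $I_\nu$ that are congruent to $a_\nu\bmod q_\nu$. For $i\ge1$, let $f_i(n)$ be the number of representations $n=M_i$ in such variables, and write $\by=(x_{0j})$. Then
\begin{equation}\label{R}
R(\sB;\bq,\ba)=\sum_{\by}\sum_{v\in\ZZ}\prod_{i=1}^rf_i\big(v+c_iM_0(\by)\big).
\end{equation}
For fixed $\by$, the variable $v$ lies in an interval of length $O(P')$, and $f_i(n)\le\tau(n)^{n_i}$. If $P'\ge P^{1/2}$, then H\"older's inequality and Shiu's theorem \cite{Sh} give $R(\sB)\ll VL^{O(1)}$. If $P'<P^{1/2}$, the divisor bound gives $R(\sB)\ll VP^{\varepsilon/2}\le V\Lambda^\varepsilon$. This proves the first claim of Theorem \ref{thm1} when $P$ is bounded, and also when $\Lambda>L^A$ with $A$ large in terms of $\varepsilon$.

In the rest of this section we assume that $P$ is large, that $\Lambda\le L^A$, and that $q_\nu\le L^A$. No lower bound on the $X_\nu$ is needed yet. Order the variables so that $X_{i1}=\max_jX_{ij}$. Then $X_{i1}\ge P^\eta$ for $0\le i\le r$, where $\eta>0$ depends only on \eqref{eq}. Put $\bz_i=(x_{ij})_{j\ge2}$ and $\bz=(\bz_0,\dots,\bz_r)$, and write
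$$
M_0=d_0x_{01}^{l_1},\qquad M_i=d_ix_{i1}\quad(i\ge1).
$$
For $\theta\in\QQ/\ZZ$ let $\den\theta$ be its denominator, and put
$$
S_i(\theta,\bz_i)=\int_{a_{i1}+q_{i1}\widehat\ZZ}e\big(-\theta M_i(x,\bz_i)\big)\dd x\qquad(0\le i\le r),
$$
where $\widehat\ZZ$ has measure one. For $i\ge1$ this equals $q_{i1}^{-1}e(-\theta d_ia_{i1})$ if $d_iq_{i1}\theta=0$, and vanishes otherwise. By orthogonality,
\begin{equation}\label{fi}
f_i(n)=\sum_{\bz_i}\frac{1_{d_iI_{i1}}(n)}{|d_i|}\sum_{\theta\in\QQ/\ZZ}S_i(\theta,\bz_i)e(\theta n).
\end{equation}

We now choose the major arcs. Let $\vartheta>0$ be small and $C_1$ large, both in terms of \eqref{eq}, and put
$$
Z=\lfloor P^\vartheta\rfloor,\quad T=\exp((\log L)^3),\quad\delta_0=T^{-r-1},\quad Q=\exp((\log L)^{C_1}).
$$
Call $x_{0j}$ \emph{short} if $X_{0j}<Z^2$, and \emph{long} otherwise. In particular $x_{01}$ is long. For a long variable, define positive integers $u_j$ and $k_j$ by
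$$
Z\le X_{0j}Z^{-u_j}<Z^2,\qquad k_j=q_{0j}\big\lfloor\delta_0X_{0j}/(q_{0j}Z^{u_j})\big\rfloor.
$$
Given the values of the short variables, put
$$
\beta=\prod_{\text{short}}|x_{0j}|^{l_j}\prod_{\text{long}}k_j^{l_j},\qquad E=\sum_{\text{long}}u_jl_j,\qquad\Theta=\{\theta\in\QQ/\ZZ:\den{\beta\theta}\le Q\}.
$$
Then
\begin{equation}\label{beta}
\beta\le P^{O(\vartheta)},\qquad1\le E\ll1/\vartheta,\qquad\delta_0^{O(1)}P\le\beta Z^E\ll P,
\end{equation}
where the constant in $O(\vartheta)$ depends only on \eqref{eq}. Let $f_i^\sharp$ be the function obtained from \eqref{fi} by restricting $\theta$ to $\Theta$. Note that it depends on the short variables.

\begin{lem}\label{minor}
If every $f_i$ in \eqref{R} is replaced by $f_i^\sharp$, the sum changes by $O(VL^{-A})$.
\end{lem}

{\it Proof.} Fix the short variables. We begin with pointwise bounds, and abbreviate $d=d_i$, $q=q_{i1}$. The set $\Theta$ contains either all or none of the fractions with a given denominator. The sum over $\theta$ in $f_i^\sharp$ is therefore $1/q$ times a sum of at most $\tau(dq)$ Ramanujan sums. Each is at most $(dq,n-da_{i1})\le q(d,n)$ in modulus. So a single $\bz_i$ contributes at most
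\begin{equation}\label{point}
\tau(dq)(d,n)/|d|
\end{equation}
to $|f_i^\sharp(n)|$. At most $\tau(d)^{n_i}$ vectors $\bz_i$ share a value of $d$. It follows that $f_i$ and $f_i^\sharp$, and all their subsums over $\bz_i$, are $O(L^{O(1)}\tau(n)^{O(1)})$. They are supported on $0<|n|\ll P$.

Let $t=A_1\log L$. The terms with $\Omega(d)>t$, in either $f_i$ or $f_i^\sharp$, form a function whose $\ell^1$-norm is
$$
\ll P\tau(q)\sum_{d\ll P}\frac{\tau(d)^{O(1)}}d\Big(\frac32\Big)^{\Omega(d)-t}\ll PL^{O(1)}\Big(\frac23\Big)^t.
$$
By H\"older's inequality, deleting these terms changes the sum over $v$ by $O(PL^{-2A})$, once the constant $A_1$ is large enough. This is acceptable, since $X_0P\ll VL^A$. We delete them and keep the same notation. An integer $0<|n|\ll P$ has at most $L^{O(\log L)}$ divisors with $O(\log L)$ prime factors. Using $(d,n)\le\sum_{b\mid(d,n)}b$ in \eqref{point}, we see that $f_i$ and $f_i^\sharp$ are now bounded by $L^{O(\log L)}$, which is $o(T)$.

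Next we examine the function
$$
g(m)=T^{-1}(f_i-f_i^\sharp)(a+\beta m),
$$
for an arbitrary integer $a$. The vector $\bz_i$ contributes to $f_i(a+\beta m)$ the indicator function of a progression. This is the intersection of an interval $I$ with a class $m_0\bmod d'$, where $d'=|d|q/(dq,\beta)$, unless the relevant congruence for $m$ is insoluble. Group the $\theta\in\Theta$ according to the value of $\varphi=\beta\theta$. In the insoluble case $\bz_i$ contributes nothing to $f_i^\sharp(a+\beta m)$ either. Otherwise it contributes
\begin{equation}\label{trunc}
\frac{1_I(m)}{d'}\sum_{\substack{d'\varphi=0\\ \den\varphi\le Q}}e\big(\varphi(m-m_0)\big).
\end{equation}
By the divisor formula for Ramanujan sums, \eqref{trunc} is a linear combination of the progressions $I\cap(m_0+b\ZZ)$ with $b\mid d'$ and $b\le Q$. The coefficient of such a progression is at most $\tau(d')b/d'$ in modulus. The number $(dq,\beta)$ is a divisor of $\beta$ with $O(\log L)$ prime factors, so each $d'$ arises from at most $L^{O(\log L)}$ vectors $\bz_i$. Hence $g$ is a linear combination of progressions with moduli at most $P^{1-\eta/2}$. We have $|g|\le1$, and for each modulus the absolute values of the coefficients sum to at most $1$.

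Consider a progression $\sA_0$ of modulus $q'\le Q$. When \eqref{trunc} is summed over $\sA_0$, the terms with $q'\varphi\ne0$ give $O(Q^3)$. Every $\varphi$ with $d'\varphi=q'\varphi=0$ occurs in \eqref{trunc}, and these terms give the number of $m\in\sA_0\cap I$ with $m\equiv m_0\bmod d'$, up to $O(Q^3)$. There are $O(P^{1-\eta})$ vectors $\bz_i$, so
\begin{equation}\label{equi}
\sum_{m\in\sA_0}g(m)\ll P^{1-\eta/2}.
\end{equation}
Suppose now that $g$ is supported on $[H]$, with $H\asymp P/\beta$. By \eqref{beta} we have $H\ge P^{1-\eta/4}$. A progression of modulus greater than $Q$ has at most $H/Q+1$ elements in $[H]$. Together with \eqref{equi}, Lemma \ref{typeI} therefore shows that
\begin{equation}\label{unif}
\|g\|_{U^{s+1}[H]}<\delta_0^{C_2}
\end{equation}
for any fixed $s$ and $C_2$, provided that $C_1$ is large enough in terms of these.

By telescoping, it remains to bound the sum
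$$
\Sigma=\sum_{\by}\sum_v\prod_{i=1}^rg_i\big(v+c_iM_0(\by)\big),
$$
in which only the long variables are summed. Here each $g_i$ is one of $f_i/T$, $f_i^\sharp/T$ and $(f_i-f_i^\sharp)/T$, and one $g_i$ is of the last kind. Let $X^*$ be the product of the $X_{0j}$ over the long variables. For $z\in[Z]$, replace each long $x_{0j}$ by $x_{0j}+k_jz^{u_j}$. The shift is a multiple of $q_{0j}$ and is at most $\delta_0X_{0j}$, so $\Sigma$ changes by $O(\delta_0X^*P)$. Average over $z$. For fixed $\by$, the monomial $M_0$ has become a polynomial in $z$ of degree $E$, with leading coefficient $\pm\beta$ and with values $O(P)$.

We apply Lemma \ref{vN}, with a constant multiple of $P$ in place of $P$ and with $\delta=\delta_0^{O(1)}$. Its hypotheses on the polynomial hold by \eqref{beta}, and $E$ takes only finitely many values. Its conclusion would contradict \eqref{unif}. Hence each $\by$ contributes $O(\delta_0P)$, and $\Sigma\ll\delta_0X^*P$. Multiply by $T^r$ and sum over the short variables. The result is $O(X_0P/T)$, which proves the lemma.

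\medskip

We now carry out the sums over $v$ and $x_{01}$. Put
$$
\Xi=\Big\{\bth\in(\QQ/\ZZ)^{r+1}:\ \sum_{i=1}^r\theta_i=0,\quad\theta_0+\sum_{i=1}^rc_i\theta_i=0\Big\}.
$$
Let $\ell(h,\bz)$ be the length of the interval of real $v$ with $v+c_ih\in d_iI_{i1}$ for $1\le i\le r$, and define
$$
J(\bz)=\frac1{|d_1\cdots d_r|}\int_{I_{01}}\ell(d_0x^{l_1},\bz)\dd x.
$$
Insert the definition of $f_i^\sharp$ into the sum in Lemma \ref{minor}. There are $P^{O(\vartheta)}$ choices for $\theta_1,\dots,\theta_r$, and their denominators are $P^{O(\vartheta)}$. Up to an error $P^{O(\vartheta)}$, the sum over $v$ vanishes if $\theta_1+\dots+\theta_r\ne0$, and otherwise equals $e(-\theta_0M_0)\ell(M_0,\bz)$ with $\bth\in\Xi$. As a function of $x_{01}$, the length $\ell(M_0,\bz)$ has size and total variation $O(P)$. Summing $x_{01}$ in classes modulo $q_{01}\den{\theta_0}$, we obtain $S_0(\theta_0,\bz_0)\int\ell\dd x$ with an error $P^{1+O(\vartheta)}$. Since $\sum_{\bz_i}|d_i|^{-1}\ll1$ for $i\ge1$, and $X_{01}\ge P^\eta$, the errors add up to $O(X_0P^{1-\eta/2})$. We conclude that
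\begin{equation}\label{major}
R(\sB;\bq,\ba)=\sum_{\bz}J(\bz)\sum_{\substack{\bth\in\Xi\\ \theta_1,\dots,\theta_r\in\Theta}}\prod_{i=0}^rS_i(\theta_i,\bz_i)+O(VL^{-A}).
\end{equation}

\section{The singular series}

Put $\kappa_0=2\kappa$, and $\kappa_i=1$ for $i\ge1$.

\begin{lem}\label{Sbound}
Uniformly in $\bq$ and $\ba$, one has
$$
S_i(\theta,\bz_i)\ll\den\theta^{-\kappa_i}\prod_{j\ge2}(\den\theta,x_{ij})\qquad(0\le i\le r).
$$
\end{lem}

{\it Proof.} Write $b=\den\theta$ and $q=q_{i1}$. For $i\ge1$ the integral vanishes unless $b\mid d_iq$, and then $|S_i|=1/q\le(b,d_i)/b$.

For $i=0$, it is $1/q$ times the mean value of $e(-\theta d_0(a_{01}+qx)^{l_1})$. The leading coefficient of this polynomial has denominator at least $b/((b,d_0)q^{l_1})$. Hua's estimate \cite[Theorem 7.1]{Va} saves any power of this denominator with exponent less than $1/l_1$. As $\kappa_0l_j\le1/2$ for all $j$, we find that
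$$
S_0\ll q^{-1}\big((b,d_0)q^{l_1}/b\big)^{\kappa_0}\le b^{-\kappa_0}\prod_{j\ge2}(b,x_{0j}).
$$

\medskip

For $\bth\in\Xi$ put $w_\varepsilon(\bth)=\prod_{i=0}^r\den{\theta_i}^{\varepsilon-\kappa_i}$. Let $\Xi_p$ be the $p$-primary part of $\Xi$.

\begin{lem}\label{conv}
There is $\varepsilon_1>0$ such that the sum of $w_{\varepsilon_1}$ over $\Xi_p\setminus\{0\}$ is $O(p^{-1-\kappa})$. In particular, the sum of $w_{\varepsilon_1}$ over $\Xi$ converges.
\end{lem}

{\it Proof.} Consider the $\bth\in\Xi_p$ with $\max\den{\theta_i}=p^k$, where $k\ge1$. By the relations that define $\Xi$, this maximum is attained for at least two indices $i\ge1$, say $1$ and $2$. Once $\theta_0,\theta_3,\dots,\theta_r$ are chosen, there are at most $|c_1-c_2|$ possibilities for $(\theta_1,\theta_2)$. These terms therefore contribute
$$
\ll(k+1)^rp^{k(r+1)\varepsilon_1}\cdot p^{-2k}\cdot p^{k(1-2\kappa)}\ll p^{-k(1+\kappa)}
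$$
if $\varepsilon_1$ is small. Now sum over $k$. The last claim follows because $\Xi$ is the direct sum of the $\Xi_p$ and $w_{\varepsilon_1}$ is multiplicative.

\medskip

We can now complete the proof of Theorem \ref{thm1}. Let $\Pi$ be the product of the $X_\nu$ over the entries of $\bz$. Then $J(\bz)\ll V/\Pi$. For every $X\ge1$ one has $\sum_{X\le x\le2X}(b,x)\le2X\tau(b)$. Hence, by Lemma \ref{Sbound}, the terms in \eqref{major} with a given $\bth$ have absolute values summing to $O(Vw_{\varepsilon_1/2}(\bth))$. Lemma \ref{conv} now gives $R(\sB)\ll V$, which is the remaining case of the upper bound.

The same estimate shows that the terms with $\max\den{\theta_i}>Q_1=L^{2A/\varepsilon_1}$ contribute $O(VL^{-A})$. For the others, the condition $\theta_i\in\Theta$ holds automatically. Suppose now that all $X_\nu\ge\exp(\sqrt{\log P})$, and fix one of the remaining $L^{O(1)}$ vectors $\bth$. The product of the $S_i(\theta_i,\bz_i)$ and the congruence conditions on $\bz$ have a period of size $L^{O(1)}$. If an entry $x_\nu$ of $\bz$ moves by $h$, then $J(\bz)$ changes by $O(|h|X_\nu^{-1}L^AV/\Pi)$. We may therefore sum $\bz$ in residue classes and replace the sums by integrals, with an error $O(VL^{O(1)}/\min X_\nu)$.

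In the coordinates $v,x_{01},\bz$ one has $|\omega|=\mathrm dv\dd x_{01}\dd\bz/|d_1\cdots d_r|$, so the integral of $J$ is $\vol(\sB)$. This gives
$$
R(\sB;\bq,\ba)=\vol(\sB)\sum_{\substack{\bth\in\Xi\\ \max\den{\theta_i}\le Q_1}}\prod_{i=0}^rS_i(\theta_i)+O(VL^{-A}),
$$
where $S_i(\theta)$ is the integral of $e(-\theta M_i)$ over $\prod_j(a_{ij}+q_{ij}\widehat\ZZ)$. On integrating Lemma \ref{Sbound}, we see that the summand is $O(w_{\varepsilon_1/2}(\bth))$. So the sum may be extended to all of $\Xi$, and it then factors over the primes.

The factor at $p$ is the sum over $\Xi_p$ of the corresponding $p$-adic integrals. On $\Xi$ we have
$$
\sum_{i=0}^r\theta_iM_i=\sum_{i=1}^r\theta_i(M_i-c_iM_0).
$$
Hence the terms with $p^k\bth=0$ add up to the expression whose limit defines $\sigma_p$. The term $\bth=0$ equals $\prod|q_\nu|_p$. The other terms are $O(w_{\varepsilon_1}(\bth))$, by the bound just obtained with $\bq$ replaced by its $p$-part. Lemma \ref{conv} now gives the estimate for $\sigma_p$, and Theorem \ref{thm1} is proved.

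\section{The universal torsor}

Let $\sV$ be as in Theorem \ref{thm2}. It is rational, so its Picard group is free. Number the members removed in the definition of $\sU$ from $0$ to $r$, so that all except possibly the first are reduced. Let $D_\nu$ run through their components and the horizontal divisors, and let $x_\nu$ be the canonical section of $D_\nu$. Hausen and S\"u\ss\ \cite[Theorem 1.3]{HS} proved that the $x_\nu$ generate the Cox ring over $\overline\QQ$, and that the ideal of relations is generated by the linear relations among the monomials $M_0,\dots,M_r$ that define the chosen members. Since $\sV$ is split, this presentation holds over $\QQ$.

The $M_i$ are pairwise independent elements of a space of dimension two. In a basis $M_0,v$ we have $M_i=b_i(v+c_iM_0)$ for $i\ge1$, with $b_i\ne0$ and distinct $c_i$. We rescale $v$ to make the $c_i$ integral, and $x_{i1}$ to make $b_i=1$. The spectrum of the Cox ring is then the variety $\sY$ defined by \eqref{eq}.

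We recall some standard facts; see \cite[\S\S1.6, 3.3]{ADHL} and \cite{Sa}. The torus $G=\operatorname{Hom}(\Pic\sV,\mathbb G_m)\cong\mathbb G_m^\rho$ acts on $x_\nu$ through the class of $D_\nu$, and these classes generate the effective cone. Fix a very ample class $D$, and let $\sY^\circ\subset\sY$ be the open set where some monomial of degree $D$ is non-zero. Then $\sY^\circ\to\sV$ is a $G$-torsor, and the preimage of $\sU$ is the set where no $x_\nu$ vanishes. As $\sY^\circ$ is smooth, $\omega$ is regular and nowhere zero on it. This form transforms by the character
$$
-K=\sum_\nu D_\nu-(r-1)F,
$$
where $F$ is the class of the pencil. Now $rF$ is the sum of the $D_{ij}$ with $i\ge1$. Hence $-K$ is a positive combination of all the $D_\nu$, and lies in the interior of the effective cone. We also fix a cocharacter $y_0$ of $G$ with $D_\nu\cdot y_0\ge1$ for all $\nu$, for example the class of a complete intersection of ample divisors.

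Let $s$ be a non-vanishing local section of the anticanonical bundle. Contracting $\omega$ with $s$ and with the invariant vector fields $g_i\partial/\partial g_i$ of $G$ gives a function $\tilde s$ on the torsor. For each place $v$, put $\Phi_v=|\tilde s|_v/\|s\|_v$. This is independent of $s$, and defines a positive continuous function on $\sY^\circ(\QQ_v)$ that is homogeneous of degree $-K$. By the product formula, the image of $\bx\in\sY^\circ(\QQ)$ has height $\prod_v\Phi_v(\bx)$. By the definition of the Tamagawa measure, in any local trivialisation of the torsor one has
\begin{equation}\label{tam}
|\omega|_v=\Phi_v\dd m_v\dd^\times g,\qquad\mathrm d^\times g=\prod_i\mathrm dg_i/|g_i|_v.
\end{equation}

For each prime $p$ we choose a compact open set $\sF_p\subset\sY^\circ(\QQ_p)$, with integral coordinates, that meets each fibre over $\sV(\QQ_p)$ in exactly one orbit of $G(\ZZ_p)$. To construct one, take continuous sections over a finite partition of $\sV(\QQ_p)$ into compact open sets, form their $G(\ZZ_p)$-orbits, and translate by a large power of $y_0(p)$. For all large $p$, the torsor extends over a smooth projective model of $\sV$ over $\ZZ_p$ that induces the metric. We then take for $\sF_p$ the set of $\bx\in\sY(\ZZ_p)$ at which some monomial of degree $D$ is a unit, and we have $\Phi_p=1$ on $\sF_p$. Since $D$ is base point free, for each $\nu$ there is a monomial of degree $D$ that omits $x_\nu$. So, for large $p$,
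\begin{equation}\label{two}
\bx\in\sY(\ZZ_p)\setminus\sF_p\quad\Longrightarrow\quad p\text{ divides at least two coordinates of }\bx.
\end{equation}
By \eqref{tam}, for every $p$ we have
\begin{equation}\label{local}
\int_{\sF_p}\Phi_p^{-1}|\omega|_p=\Big(1-\frac1p\Big)^\rho m_p(\sV(\QQ_p)).
\end{equation}
The torus $G$ is split and $\QQ$ has class number one. Hence every point of $\sV(\QQ)$ has exactly $2^\rho$ rational lifts that lie in $\sF_p$ for all $p$.

We abbreviate $\Phi=\Phi_\infty$ and $B^*=B(\log B)^{\rho-1}$. A function on $\sV(\RR)$ is also regarded as a function on $\sY^\circ(\RR)$.

\begin{lem}\label{volume}
Let $\Psi\ge0$ be integrable on $\sV(\RR)$. Let $U=U(B)$ satisfy $U\gg1$ and $\log U=o(\log B)$, and let $\mathscr R$ be the set of $\bx\in\sY(\RR)$ with $\min|x_\nu|\ge U$ and $\Phi(\bx)\le B$. Then $|x_\nu|\le B^{O(1)}$ on $\mathscr R$, and
$$
\int_{\mathscr R}\Psi\,|\omega|=\Big(2^\rho\alpha\int_{\sV(\RR)}\Psi\dd m_\infty+o(1)\Big)B^*.
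$$
\end{lem}

{\it Proof.} Choose a measurable section $\xi\mapsto(\xi_\nu)$ of $\sY^\circ(\RR)\to\sV(\RR)$ with bounded coordinates, on which $\Phi=1$. The fibre over $\xi$ consists of $2^\rho$ copies of $\RR^\rho$, on each of which $|x_\nu|=|\xi_\nu|e^{D_\nu\cdot y}$ and $\Phi=e^{-K\cdot y}$. By \eqref{tam}, the integral equals $2^\rho\int_{\sU(\RR)}\Psi(\xi)I(\xi)\dd m_\infty$. Here $I(\xi)$ is the integral of $e^{-K\cdot y}$ over the region
$$
-K\cdot y\le\log B,\qquad D_\nu\cdot y\ge\log(U/|\xi_\nu|)\quad\text{for all }\nu.
$$
The last conditions define a set that lies in $\mathscr C-by_0$ and contains $\mathscr C+b'y_0$. We may take $b=O(1)$ uniformly in $\xi$, and $b'=o(\log B)$ for each fixed $\xi$. Since $-K$ is interior to the effective cone, the first inclusion gives $|y|\ll\log B$, and so the bound for $|x_\nu|$.

The linear form $-K\cdot y$ carries Lebesgue measure on $\mathscr C$ to $\alpha t^{\rho-1}\dd t$. Hence both translates of $\mathscr C$ give integrals asymptotic to $\alpha B^*$. Thus $I(\xi)\ll B^*$ uniformly, and $I(\xi)\sim\alpha B^*$ pointwise. The lemma follows by dominated convergence.

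\section{The hyperbola method}

In this section we sum Theorem \ref{thm1} over the boxes below the hypersurface $\Phi=B$. Let $\mathscr N(B)$ be the set of $\bx\in\sY(\ZZ)$ with non-zero coordinates and $\Phi(\bx)\le B$.

We need to know that $\Phi$ varies slowly. Write $-K=D'-D''$ with very ample $D'$ and $D''$. Then $\Phi=\phi\cdot|\bx|_{D'}/|\bx|_{D''}$, where $|\bx|_{D'}$ is the largest modulus of a monomial of degree $D'$, and $\phi$ is continuous and positive on $\sV(\RR)$. Consider two points of $\sY(\RR)$ with non-zero coordinates. If the ratios of corresponding coordinates are $\asymp1$ in modulus, then so is the ratio of the values of $\Phi$. If they are all $1+O(\lambda)$, the images of the points in the embedding by $D'$ have distance $O(\lambda)$. The ratio of the values of $\Phi$ then tends to $1$ with $\lambda$, uniformly.

The function $\Lambda(\bx)=\max|M_i|/\min|M_i|$ descends to $\sU(\RR)$, and is bounded by a sum of absolute values of rational functions. By resolution of singularities we can fix $\varepsilon>0$ such that $\Lambda^\varepsilon$ is integrable on $\sV(\RR)$.

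Partition the set $\min|x_\nu|\ge1$ into the boxes $X_\nu\le\pm x_\nu<2X_\nu$, where the $X_\nu$ are powers of $2$. We retain only the boxes that contain a point of $\sY(\RR)$ with $\Phi\le B$. Given $\Lambda_0\ge1$, call such a box \emph{regular} if
$$
\Lambda\le\Lambda_0\quad\text{and}\quad\min X_\nu\ge\exp((\log B)^{2/3}).
$$
By Lemma \ref{volume} we have $P\le B^{O(1)}$. So for large $B$ the asymptotic formula in Theorem \ref{thm1} applies to all regular boxes and their sub-boxes, and $L\to\infty$ uniformly on them.

\begin{lem}\label{boxes}
One has $\vol(\sB)\ll V$ and $\sum_\sB V\ll B^*$. The sum of $V\Lambda^\varepsilon$ over the irregular boxes is at most $(\psi(\Lambda_0)+o(1))B^*$, where $\psi(\Lambda_0)\to0$ as $\Lambda_0\to\infty$.
\end{lem}

{\it Proof.} Suppose that $P_1=\min_{i\ge1}P_i$, say. Then $P_i\asymp P$ for $i\ge2$. Use all $x_\nu$ other than $x_{21},\dots,x_{r1}$ as coordinates on $\sY$. In these coordinates $|\omega|$ has density $\prod_{i\ge2}|x_{i1}/M_i|$, which gives $\vol(\sB)\ll V$.

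Now start from a point of $\sB\cap\sY(\RR)$, and let these coordinates vary by factors sufficiently close to $1$. Then $M_2,\dots,M_r$ change by a small multiple of $P$. Hence the enlarged set $\sB^*$ defined by $X_\nu/4\le|x_\nu|\le4X_\nu$ has volume $\gg V$. On $\sB^*\cap\sY(\RR)$ we have $\Phi\ll B$, and $\Lambda(\bx)$ is comparable with the parameter $\Lambda$ of the box. Each point lies in $O(1)$ of the sets $\sB^*$.

The bound for $\sum V$ now follows from Lemma \ref{volume} with $\Psi=1$. For the boxes with $\Lambda>\Lambda_0$, take for $\Psi$ the restriction of $\Lambda^\varepsilon$ to the set where $\Lambda\gg\Lambda_0$. For the other irregular boxes, take $\Psi=\Lambda^\varepsilon$ and subtract the formulae for $U=1/4$ and $U=5\exp((\log B)^{2/3})$.

\begin{lem}\label{count}
Fix $q$ and $\ba$, and form the densities $\sigma_p$ with all $q_\nu=q$. The number of $\bx\in\mathscr N(B)$ with $\bx\equiv\ba\bmod q$ is
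$$
\Big(2^\rho\alpha\,m_\infty(\sV(\RR))\prod_p\sigma_p+o(1)\Big)B^*.
$$
\end{lem}

{\it Proof.} By Lemma \ref{boxes} and the upper bound in Theorem \ref{thm1}, the irregular boxes contribute $O((\psi(\Lambda_0)+o(1))B^*)$, both to the count and to the volume of the set $\Phi\le B$. Fix a small $\lambda$, the reciprocal of an integer, and cut each regular box into sub-boxes with sides $\lambda X_\nu$. On each of these, $\Phi$ varies by a factor at most $1+\lambda'$, where $\lambda'\to0$ with $\lambda$.

We obtain an upper bound from the sub-boxes that meet the set $\Phi\le B$, and a lower bound from those that meet $\Phi\le B/(1+\lambda')$. Apply Theorem \ref{thm1} to each sub-box. By Lemma \ref{boxes}, the errors sum to $o(B^*)$. By Lemma \ref{volume}, in both cases the volumes sum to
$$
\big(2^\rho\alpha\,m_\infty(\sV(\RR))+O(\lambda'+\psi(\Lambda_0))+o(1)\big)B^*.
$$
Let $B\to\infty$, and then $\lambda\to0$ and $\Lambda_0\to\infty$.

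\begin{lem}\label{tail}
The number of $\bx\in\mathscr N(B)$ that have two coordinates with a common prime factor $p>w$ is $O(w^{-\kappa}B^*)+o(B^*)$.
\end{lem}

{\it Proof.} As before, it suffices to treat a regular box $\sB$, and to obtain the bound $O(w^{-\kappa}V)+o(V)$ with an implicit constant independent of $\Lambda_0$. Let $A_0$ be a large constant. For $w<p\le L^{A_0}$, apply Theorem \ref{thm1} with $A=A_0+1$, with two of the $q_\nu$ equal to $p$ and the others equal to $1$. The product of the local densities is $O(p^{-1-\kappa})$. These primes therefore contribute $O(w^{-\kappa}V+VL^{-1})$.

For $p>L^{A_0}$ we use \eqref{R}. Consider the tuples formed by $\by$, $v$ and the coordinates absent from \eqref{eq}, for which all $v+c_iM_0$ are non-zero and $O(P)$. There are $O(V)$ of them, where constants may now depend on $\Lambda_0$. If $p$ divides both $v+c_iM_0$ and $v+c_{i'}M_0$, with $i\ne i'$, then it divides some $x_{0j}$. So if $p$ divides two coordinates of $\bx$, one of three things happens:
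\begin{itemize}
\item $p$ divides two entries of the tuple other than $v$;
\item $p$ divides one such entry and some $v+c_iM_0$;
\item $p^2$ divides some $v+c_iM_0$.
\end{itemize}
All these integers are non-zero, so each event holds for $O(Vp^{-2})$ tuples. In total there are $O(VL^{-A_0})$ such tuples. Each tuple corresponds to at most $\prod_i\tau(v+c_iM_0)^{n_i}$ points $\bx$, and the sum of the squares of these weights over all tuples is $O(VL^{O(1)})$. By Cauchy's inequality, the large primes contribute $O(VL^{-1})$ if $A_0$ is large enough.

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

By Section 6, $2^\rho N(B)$ is the number of $\bx\in\sY(\ZZ)$ with non-zero coordinates that lie in $\sF_p$ for all $p$ and satisfy $\Phi(\bx)\prod_p\Phi_p(\bx)\le B$. Let $w$ be so large that \eqref{two} holds, and $\Phi_p=1$ on $\sF_p$, for all $p>w$. The product $\prod_{p\le w}\Phi_p$ is bounded below on $\prod_{p\le w}\sF_p$, independently of $w$. By \eqref{two} and Lemma \ref{tail}, we may drop the conditions at the primes $p>w$ at the cost of an error $O(w^{-\kappa}B^*)+o(B^*)$.

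Choose $q$, composed of the primes $p\le w$, so that $\prod_{p\le w}\sF_p$ is a disjoint union of sets
$$
\prod_{p\le w}\{\bx\in\sY(\ZZ_p):\bx\equiv\ba\bmod q\},
$$
on each of which $\prod_{p\le w}\Phi_p$ has a constant value $\phi_\ba$. Apply Lemma \ref{count} to each of these classes, with $B/\phi_\ba$ in place of $B$. For $p\le w$, the equations \eqref{eq} have independent gradients at all points of $\sY(\ZZ_p)$ in the class. Hence $\sigma_p$ is the $|\omega|_p$-measure of the set of these points. For $p>w$ we have $\sigma_p=1+O(p^{-1-\kappa})$, independently of $\ba$. On summing over $\ba$ and using \eqref{local}, we find that
$$
\frac{N(B)}{B^*}=\alpha\,m_\infty(\sV(\RR))\big(1+O(w^{-\kappa})\big)\prod_{p\le w}\Big(1-\frac1p\Big)^\rho m_p(\sV(\QQ_p))+O(w^{-\kappa})+o(1).
$$
The Euler product converges to a positive limit \cite{Pe}. Let $B\to\infty$, and then $w\to\infty$. This proves Theorem \ref{thm2}.

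\medskip

Finally, consider the cubic surface in Theorem \ref{thm3}. The group $\mathbb G_m$ acts by $(x_0,x_1)\mapsto(\lambda x_0,\lambda^{-1}x_1)$, with invariant $t=x_2/x_3$. The only singular points are $(1:0:0:0)$ and $(0:1:0:0)$. Near the first, the equation takes the form $x_3x_1'=x_2^3$, where $x_1'-x_1$ is a quadratic form in $x_2,x_3$. The second is symmetric to it, so both have type $\mathbf A_2$.

Let $\sV$ be the minimal resolution. It has Picard rank $7$, and the action lifts to it. Over each singular point lie two curves, along which $(x_2,x_3)$ vanishes to orders $(1,1)$ and $(1,2)$. Both are defined over $\QQ$. The first is horizontal. The second belongs to the member $t=\infty$, whose remaining component is the line $x_2=x_3=0$. The member $t=a_i$ consists of two rational lines, each of multiplicity one, and all other members are smooth conics.

Thus $\sV$ is split, and only the member $t=\infty$ can be non-reduced. If we remove the four special members and the horizontal curves, then $\sU$ is the complement of the seven lines. The resolution is crepant, so the standard height on $\mathbb P^3$ pulls back to an anticanonical height. Theorem \ref{thm3} now follows from Theorem \ref{thm2}.

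\end{document}
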